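\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{On the cohomological dimension of discrete isometry groups of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible Riemannian symmetric space of noncompact type and rank at least two. We prove, with finitely many possible exceptions in each rank, that a torsion-free discrete isometry group of $X$ with infinite covolume and injectivity radius bounded below has cohomological dimension at most the dimension of the largest proper totally geodesic submanifold of $X$. This bound is attained. For $SU(p,q)$ and $Sp(p,q)$ the resulting codimension is twice and four times the rank.
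\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n$-dimensional irreducible Riemannian symmetric space of noncompact type and rank $r$, and let $\Gamma$ be a torsion-free discrete group of isometries of $X$. The cohomological dimension $\cd(\Gamma)$ is the largest degree in which $\Gamma$ has nonzero cohomology with coefficients in some $\Z\Gamma$-module. It equals $n$ precisely when $M=\Gamma\bs X$ is compact. In this paper we study how large it can be when $M$ has infinite volume.

Kapovich (\cite{Ka}) bounded the homological dimension of Kleinian groups in terms of the critical exponent. Connell, Farb and McReynolds (\cite{CFM}) combined this approach with property (T) and obtained a dimension gap for $Sp(1,q)$ and $F_4^{-20}$. Connell, McReynolds and Wang conjectured that a finitely generated subgroup of infinite index in a torsion-free cocompact lattice has homological dimension at most $n-r$ (\cite[Conjecture 2]{CMW2}). For $r\geq 2$ they proved the bound $n-\alpha r$ for finitely generated Zariski dense non-lattices which have injectivity radius bounded below and satisfy an additional growth condition. Here $\alpha\geq 1/8$ in general, and $\alpha=1/4$ for $SU(p,q)$ and $Sp(p,q)$. They have stronger bounds when the limit cone is regular. Their method is a volume contracting flow (\cite{CMW1}), which was also used by Fr\k{a}czyk and Lowe (\cite{FL}). The rank is also the threshold in the recent vanishing theorem for cohomology with $L^p$-coefficients in \cite{BBBS}.

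The obvious examples of large dimension are cocompact lattices of totally geodesic submanifolds. The smallest codimension of a proper totally geodesic submanifold is the index $i(X)$ of Onishchik (\cite{On}). It is now known for every $X$ (\cite{BO}), and usually it is larger than $r$. We show that in almost all cases of a given rank the true size of the gap is the index.

\begin{theorem}\label{main}
Fix $r\geq2$. For all but finitely many irreducible Riemannian symmetric spaces $X$ of noncompact type and rank $r$ the following holds. If $\Gamma$ is a torsion-free discrete group of isometries of $X$ such that $\Gamma\bs X$ has infinite volume and injectivity radius bounded away from zero, then
\[
\cd(\Gamma)\leq \dim(X)-i(X).
\]
\end{theorem}

\noindent The hypotheses hold for every subgroup of infinite index in a torsion-free cocompact lattice. We assume neither finite generation nor Zariski density.

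The only infinite families of fixed rank $p$ are the noncompact Grassmannians
\[
X_{p,q}(\F)=U(p,q;\F)/\bigl(U(p;\F)\times U(q;\F)\bigr),\qquad \F\in\{\R,\C,\HH\}.
\]
With $d=\dim_\R\F$, they have dimension $dpq$ and, for large $q$, index $dp$. Theorem \ref{main} is therefore a consequence of a more precise statement.

\begin{theorem}\label{grass}
Let $p\geq2$. There is a number $q_0=q_0(p,\F)$ such that for $q\geq q_0$ and $X=X_{p,q}(\F)$ the following statements hold.
\begin{itemize}
\item[\rm(1)] If $\Gamma$ is a torsion-free discrete group of isometries of $X$ such that $\Gamma\bs X$ has infinite volume and injectivity radius bounded away from zero, then $\cd(\Gamma)\leq dp(q-1)$.
\item[\rm(2)] Equality holds for a subgroup of infinite index in some torsion-free cocompact lattice.
\end{itemize}
For $\F=\R$ and $\F=\C$ one can take $q_0=2^{dp+1}p$.
\end{theorem}

\noindent This proves the conjecture of Connell, McReynolds and Wang for these spaces. For $\F=\C$ and $\F=\HH$ it replaces the conjectured gap $r$ by the optimal gaps $2r$ and $4r$. For $\F=\HH$ our proof does not give an explicit $q_0$. It also says nothing about small $q$ or about the other symmetric spaces.

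We prove the theorem by pushing a $(dp-1)$-dimensional skeleton of $M$ properly to infinity. A $j$-dimensional family of geodesic rays which is horizontal in the space of maximal isotropic subspaces spreads at the rate $e^{jR}$. On the other hand, a random ray of this type meets a given compact subset of $M$ at time $R$ with probability $O(e^{-\beta R})$, for some $\beta>dp-1$. For $j\leq dp-1$, a family in general position therefore tends to infinity as a whole. The use of spectral gaps to remove homology in high degrees is taken from \cite{CFM,CMW1,FL}. What is new is that horizontal families replace a flow, and that the gap is nearly optimal. For $\F=\HH$ the latter depends on the fact that the representation in question acts on functions and preserves positivity.

Section 2 fixes the notation and attaches a real spectral parameter to $M$. We estimate this parameter in Section 3 for $\F=\R,\C$ and in Section 4 for $\F=\HH$. Section 5 contains the construction of the horizontal families, and Section 6 the proof of Theorem \ref{grass}.

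\section{Preliminaries and notation}

Our reference for spherical functions is \cite{He}. Let $q>p\geq2$. We equip the right vector space $V=\F^{p+q}$ with the form $v^*Jw$, where $J=\diag(I_p,-I_q)$. We put $G=U(p,q;\F)$ and $K=U(p;\F)\times U(q;\F)$. Then $X=G/K$ is the set of positive definite $p$-dimensional subspaces of $V$, with base point $o=\F^p\times0$. The image $\bar G$ of $G$ in the isometry group of $X$ has finite index.

The points of $X$ are the graphs of the matrices $Z\in\F^{q\times p}$ with $\|Z\|<1$. We use the metric
\begin{equation}\label{metric}
\operatorname{Re}\tr\bigl((I-Z^*Z)^{-1}dZ^*(I-ZZ^*)^{-1}dZ\bigr).
\end{equation}
For $t\in\R^p$ let $a_t\in G$ be the hyperbolic rotation by $t_i$ in the coordinates $i$ and $p+i$, for $i=1,\ldots,p$. Then $a_to$ has distance $|t|$ from $o$. A vector $t$ is dominant if $t_1\geq\ldots\geq t_p\geq0$, and the half sum $\rho$ of the positive roots is given by
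\[
\rho_i=d(p-i)+\tfrac12d(q-p)+d-1 .
\]
We write $\one=(1,\ldots,1)$. The spherical function $\varphi_\lambda$ satisfies $\Delta\varphi_\lambda=(|\lambda|^2-|\rho|^2)\varphi_\lambda$, where $\Delta$ is the nonpositive Laplacian. For dominant $\lambda\in\R^p$ we put
\[
\beta(\lambda)=\sum_{i=1}^p(\rho_i-\lambda_i).
\]
The standard estimate \cite[Proposition 7.15]{Kn} gives a constant $C$ with
\begin{equation}\label{decay}
\varphi_\lambda(a_{R\one})\leq C(1+R)^Ce^{-\beta(\lambda)R}\qquad(R\geq0).
\end{equation}

From now on $\Gamma$ is a torsion-free discrete subgroup of $\bar G$ and $M=\Gamma\bs X$. Let $\pi$ be the representation of $G$ on $L^2(\Gamma\bs\bar G)$, whose $K$-fixed vectors form $L^2(M)$. For $h\in G$ we define the mean value operator
\[
\mathcal A_hf(gK)=\int_Kf(gkhK)\,dk .
\]
It acts on functions on $M$ and commutes with $\Delta$. It is symmetric, since $h^{-1}\in KhK$. For $f\in L^2(M)$ we have $\langle\mathcal A_hf,f\rangle=\langle\pi(h)f,f\rangle$.

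The following lemma is a Perron--Frobenius statement. Closely related results can be found in \cite{EO,LWW}.

\begin{lemma}\label{PF}
There is a dominant $\lambda\in\R^p$ with the following properties.
\begin{itemize}
\item[\rm(1)] The bottom of the spectrum of $-\Delta$ on $L^2(M)$ is $|\rho|^2-|\lambda|^2$.
\item[\rm(2)] The norm of $\mathcal A_h$ on $L^2(M)$ is at most $\varphi_\lambda(h)$, for all $h\in G$.
\item[\rm(3)] There are nonnegative unit vectors $f_j\in L^2(M)$ such that $\langle\pi(h)f_j,f_j\rangle\to\varphi_\lambda(h)$ locally uniformly. In particular, $\varphi_\lambda$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be the bottom of the spectrum. The cone of nonnegative solutions of $\Delta u=-Eu$ on $M$ is nonzero (\cite{Su}). By Harnack's inequality it has a compact base, so it contains a function $u>0$ which spans an extreme ray.

The operator $\mathcal A_h$ preserves this cone, and Harnack's inequality on $X$ gives $\mathcal A_hu\leq C_hu$. Writing $C_hu=\mathcal A_hu+(C_hu-\mathcal A_hu)$, we see from extremality that $\mathcal A_hu=\chi(h)u$ with $\chi(h)>0$. The function $\chi$ satisfies $\int_K\chi(gkh)\,dk=\chi(g)\chi(h)$, so it is spherical. A positive spherical function has a real parameter; this goes back to Furstenberg and Karpelevich, see \cite{GJT}. Hence $\chi=\varphi_\lambda$ with $\lambda$ real and dominant. Since $\chi$ is a multiple of the $K$-average of the lift of $u$, we obtain (1).

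For $f\geq0$ the Cauchy--Schwarz inequality gives $(\mathcal A_hf)^2\leq(\mathcal A_hu)\,\mathcal A_h(f^2/u)$. Integrating over $M$ and using symmetry yields $\|\mathcal A_hf\|^2\leq\chi(h)^2\|f\|^2$. This is (2).

For (3), choose nonnegative unit vectors $f_j$ with $\|\nabla f_j\|^2\to E$, and put $\Phi_j(h)=\langle\pi(h)f_j,f_j\rangle$. The functions $\Phi_j$ are equicontinuous because $\|\nabla f_j\|$ is bounded, and $\Phi_j\leq\varphi_\lambda$ by (2). The heat kernel gives a probability measure $m$ on $G$, with positive continuous density, such that $e^\Delta=\int\mathcal A_h\,dm(h)$. By Jensen's inequality,
\[
\int\Phi_j\,dm=\langle e^\Delta f_j,f_j\rangle\geq e^{-\|\nabla f_j\|^2}\longrightarrow e^{-E}=\int\varphi_\lambda\,dm .
\]
Thus $\Phi_j\to\varphi_\lambda$ in $L^1(m)$, and by equicontinuity also locally uniformly.
\end{proof}

We call $\lambda$ the parameter of $M$.

\section{The spectral gap in the real and complex cases}

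In this section $\F=\R$ or $\F=\C$. We use a Bochner formula which combines two classical operators. The first is of the kind studied by Shimura (see \cite{SZ}), and the second is the traceless part of a Hua operator (see \cite{JK}).

\begin{prop}\label{gapRC}
If $M$ has infinite volume, then its parameter satisfies $|\lambda|\leq|\rho-d\one|$. If in addition $q\geq2^{dp+1}p$, then $\beta(\lambda)>dp-1$.
\end{prop}

\begin{proof}
Put $\partial_{ai}=\partial/\partial Z_{ai}$, and let $\bar\partial_{ai}$ be the conjugate operator, which is $\partial_{ai}$ itself if $\F=\R$. At $Z=0$ the Riemannian Hessian equals the Euclidean one. The expressions
\[
D_1u=\bigl(\partial_{ai}\partial_{bj}u-\partial_{bi}\partial_{aj}u\bigr)_{a<b,\,i<j},\qquad
D_2u=\text{traceless part of }\Bigl(\sum_a\partial_{ai}\bar\partial_{aj}u\Bigr)_{i,j}
\]
at $Z=0$ are $K$-equivariant linear functions of the Hessian. So they extend to $G$-invariant differential operators from functions on $X$ to sections of homogeneous vector bundles.

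Consider $P=D_1^*D_1+\frac12D_2^*D_2$. At a covector whose squared singular values are $x_1,\ldots,x_p$, its principal symbol is a fixed positive multiple of
\[
\sum_{i<j}x_ix_j+\frac12\Bigl(\sum_ix_i^2-\frac1p\Bigl(\sum_ix_i\Bigr)^2\Bigr)=\frac{p-1}{2p}\Bigl(\sum_ix_i\Bigr)^2 .
\]
The Weyl group invariants of degree at most $3$ are spanned by $1$ and $|\lambda|^2$. Therefore $P$ is a quadratic polynomial in $\Delta$ with positive leading coefficient.

We find the two roots of this polynomial. Clearly $P$ annihilates the constants. For $y\in\F^{q\times p}$ with $y^*y=I$ consider the Poisson kernel
\[
u_y(Z)=\det(I-Z^*Z)^{d/2}\,|\det(I-y^*Z)|^{-d}.
\]
It satisfies $\Delta u_y=-E_1u_y$ with $E_1=|\rho|^2-|\rho-d\one|^2>0$, and $G$ permutes the functions $u_y$ up to constant factors. With $h_2(Y)=\frac12((\tr Y)^2+\tr Y^2)$, the quadratic term of $u_y$ at $0$ is
\begin{align*}
&-\tfrac12\tr Z^*Z+h_2(y^*Z)&&\text{if }\F=\R,\\
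&-\tr Z^*Z+|\tr y^*Z|^2+2\operatorname{Re}h_2(y^*Z)&&\text{if }\F=\C.
\end{align*}
We have $\partial_{ai}\partial_{bj}h_2(y^*Z)=\bar y_{ai}\bar y_{bj}+\bar y_{aj}\bar y_{bi}$, which is symmetric in $a$ and $b$. It follows that $D_1u_y(0)=0$. From $y^*y=I$ we see that $\sum_a\partial_{ai}\bar\partial_{aj}u_y(0)$ is a scalar matrix, so $D_2u_y(0)=0$. This holds for every $y$. By invariance, $D_1u_y$ and $D_2u_y$ vanish on all of $X$. Hence
\[
P=c\,\Delta(\Delta+E_1)\qquad\text{with }c>0 .
\]

Integration over $M$ gives $\|\Delta f\|^2+E_1\langle\Delta f,f\rangle\geq0$ for all $f\in C_c^\infty(M)$. As $\Delta$ is essentially selfadjoint, the spectrum of $-\Delta$ avoids the interval $(0,E_1)$. If $0$ were in the spectrum, it would be an eigenvalue, and a nonzero constant would be square integrable. So the spectrum lies in $[E_1,\infty)$, and Lemma \ref{PF}(1) proves the first assertion.

The entries of $\rho-d\one$ have mean $\mu=\frac12d(q-1)-1$, and
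\[
|\rho-d\one|^2=p\mu^2+\tfrac1{12}d^2p(p^2-1).
\]
If $q\geq2^{dp+1}p$, then $\mu\geq q/4\geq2^{dp-1}p$, and therefore
\[
\sum_i\lambda_i\leq\sqrt p\,|\rho-d\one|\leq p\mu+\frac{d^2p(p^2-1)}{24\mu}\leq p\mu+\frac{(dp)^2}{12\cdot2^{dp}}<p\mu+1 .
\]
Since $\sum_i\rho_i=p\mu+dp$, the second assertion follows.
\end{proof}

\section{The spectral gap in the quaternionic case}

Now let $\F=\HH$, so that $G=Sp(p,q)$. We fix $p$ and let $q$ tend to infinity. We regard $Sp(p,q)$ as a subgroup of $Sp(p,q+1)$ in the standard way, and we write $A(h)$ for the upper left $p\times p$ block of $h$. We also identify quaternionic $p\times p$ matrices with complex $2p\times2p$ matrices, and $\det$ denotes the complex determinant.

A positive definite quaternionic matrix factors uniquely as $Y=U^*DU$, with $U$ upper unitriangular and $D$ positive diagonal. For $s\in\R^p$ we put $Y^{[s]}=\prod_iD_i^{s_i}$ and
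\[
\psi_s(A)=\int_{Sp(p)}(k^*A^*Ak)^{[-s/2]}\,dk\qquad(A\in GL_p(\HH)).
\]
This is a spherical function of $GL_p(\HH)$. It is real analytic and homogeneous of degree $-\sum_is_i$. The next lemma is a special case of a limit transition of R\"osler, Koornwinder and Voit (\cite{RKV}).

\begin{lemma}\label{limit}
Let $q_l\to\infty$, and let $\lambda_l$ be real parameters for $Sp(p,q_l)$ such that $\rho-\lambda_l\to s$. Then $\varphi_{\lambda_l}(h)\to\psi_s(A(h))$ locally uniformly on $Sp(p,q)$, for every fixed $q$.
\end{lemma}

\begin{proof}
Let $(A\ \,B)$ be the first $p$ rows of $h$. Harish-Chandra's integral formula reads
\[
\varphi_\lambda(h)=\iint\bigl((Ak+By)^*(Ak+By)\bigr)^{[-(\rho-\lambda)/2]}\,dk\,dy .
\]
Here $k\in Sp(p)$, and $y\in\HH^{q_l\times p}$ runs over the matrices with $y^*y=I$; both carry the invariant probability measure. The singular values of $Ak+By$ lie between $\|h\|^{-1}$ and $\|h\|$. Moreover $\int|By|^2dy=p|B|^2/q_l\to0$. The assertion follows.
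\end{proof}

Positive definite functions on $Sp(p,\infty)$ were studied by Olshanski (\cite{Ol}), who related them to highest weight modules. We need only the following fact and include a direct proof along these lines.

\begin{prop}\label{wallach}
Assume that $h\mapsto\psi_s(A(h))$ is positive definite on $Sp(p,q)$ for every $q$, and that $\sum_is_i<4p$. Then $\psi_s=1$ or $\psi_s=\det^{-1}$.
\end{prop}

\begin{proof}
Write $\psi=\psi_s$ and $\beta=\sum_is_i$. We first show that
\begin{equation}\label{kernel}
\bigl((a,Z),(a',Z')\bigr)\longmapsto\psi\bigl(a^*(I-Z^*Z')a'\bigr)
\end{equation}
is a positive definite kernel on the set of pairs with $a\in GL_p(\HH)$, $Z\in\HH^{p\times p}$ and $\|Z\|<1$.

Any matrices $a,c$ with $a^*a-c^*c=I$ form the first $p$ columns of some $h\in Sp(p,q)$, and then $A(h^{-1}h')=a^*a'-c^*c'$. Let finitely many pairs $(a_i,Z_i)$ be given. By homogeneity we may multiply all $a_i$ by a large number, so that $a_i^*(I-Z_i^*Z_i)a_i-I=b_i^*b_i$ for some $p\times p$ matrices $b_i$. For $l=1,\ldots,L$ let $c_{il}$ have $Z_ia_i$ in its first $p$ rows, $b_i$ in $p$ further rows reserved for the pair $(i,l)$, and zeros elsewhere. We obtain elements $h_{il}$ with
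\[
A(h_{il}^{-1}h_{jl'})=a_i^*(I-Z_i^*Z_j)a_j\qquad\text{for }(i,l)\neq(j,l').
\]
Apply positive definiteness to the $h_{il}$ with coefficients $z_i/L$, and let $L\to\infty$. The diagonal terms become negligible, and our claim follows.

Next we put $Z=Z'=0$ and differentiate \eqref{kernel} at $a=a'=I$. This gives a positive semidefinite Hermitian form on the enveloping algebra of $\mathfrak{gl}_p(\HH)\otimes\C=\mathfrak{gl}_{2p}(\C)$. The quotient $W$ by its null space carries a representation $\tau$ with $\tau(Y)^*=\tau(Y^*)$. It has a cyclic vector $v$ which is annihilated by $\mathfrak{sp}(p)$, and the identity matrix acts by $-\beta$.

Since $\psi$ is spherical, the Casimir operator $\sum_{i,j}\tau(E_{ij})\tau(E_{ij})^*$ is a scalar. So all operators $\tau(Y)$ are bounded, and they define a unitary representation of $SU(2p)$ on the completion of $W$. Only finitely many irreducible representations have a given Casimir eigenvalue, and $v$ is cyclic. Hence $W$ is finite-dimensional.

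We also write $\tau$ for the corresponding local holomorphic representation of $GL_{2p}(\C)$. For quaternionic $a,a',Y$ close to $I$ we have $\psi(a^*Ya')=\langle\tau(Y)\tau(a')v,\tau(a)v\rangle$, and the vectors $\tau(a)v$ span $W$. Consequently, for every $w\in W$, the kernel
\[
\mathcal K_w(Z,Z')=\langle\tau(I-Z^*Z')w,w\rangle
\]
is positive definite near $0$ in $\HH^{p\times p}$. This space is a real form of $\C^{2p\times2p}$, and the same formula extends $\mathcal K_w$ antiholomorphically in $Z$ and holomorphically in $Z'$. It follows that $\bar P_ZP_{Z'}\mathcal K_w(0,0)\geq0$ for every holomorphic differential operator $P$ on $\C^{2p\times2p}$ with constant coefficients.

Take for $P$ the determinant of the upper left $k\times k$ block of $\partial/\partial Z$. With $f(Y)=\langle\tau(\diag(Y,I))w,w\rangle$ for $Y\in GL_k(\C)$ near $I$, the chain rule gives
\[
0\leq\bar P_ZP_{Z'}\mathcal K_w(0,0)=k!\,(-1)^k\bigl(\det(\partial/\partial Y)f\bigr)(I).
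\]
If $w$ is a unit highest weight vector for $\mathfrak{gl}_k(\C)$ of weight $m_1\geq\ldots\geq m_k$, then Capelli's identity (see \cite{HU}) gives $(\det(\partial/\partial Y)f)(I)=\prod_j(m_j+k-j)$.

Consider an irreducible summand of $W$. Its extremal weights are the permutations of $-(\eta_1,\ldots,\eta_{2p})$, where $\eta_1\geq\ldots\geq\eta_{2p}$ and $\sum_j\eta_j=\beta$. Any $k$ entries of such a weight, in decreasing order, form the $\mathfrak{gl}_k(\C)$-highest weight of a suitable extremal vector. For $k=1,2,3$ we obtain
\[
\eta_{2p}\geq0,\qquad\eta_1(\eta_{2p}-1)\geq0,\qquad\eta_1(\eta_2-1)(\eta_{2p}-2)\geq0 .
\]
The assumption $\beta<4p$ implies $\eta_{2p}<2$. So either $\eta=0$, or $\eta_2=\ldots=\eta_{2p}=1$. In the second case the summand is $\det^{-1}\otimes\,S^j(\C^{2p})^*$ for some $j\geq0$. It is irreducible under $Sp(p)$ and contains a nonzero fixed vector, namely the projection of $v$. Hence $j=0$.

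Thus $\beta\in\{0,2p\}$, and all summands are trivial or all are equal to $\det^{-1}$. By analyticity, $\psi=1$ or $\psi=\det^{-1}$ on $GL_p(\HH)$.
\end{proof}

The function $\det A(h)^{-1}$ really is positive definite. We exclude it by showing that it is not a limit of coefficients of nonnegative functions.

\begin{prop}\label{gapH}
There is a number $q_1(p)$ such that, for $q\geq q_1(p)$, the parameter of every quotient $M$ of infinite volume satisfies $\beta(\lambda)>4p-1$.
\end{prop}

\begin{proof}
Otherwise there are $q_l\to\infty$ and quotients $M_l$ of infinite volume with $\beta(\lambda_l)\leq4p-1$. Put $s^l=\rho-\lambda_l$. Since $\varphi_{\lambda_l}$ is bounded, $\lambda_l$ lies in the convex hull of the Weyl group orbit of $\rho$ (\cite[Chapter IV, Theorem 8.1]{He}). Hence $s^l_1\geq0$. Since $\lambda_l$ is dominant, $s^l_{i+1}\geq s^l_i-4$. So the entries of $s^l$ are bounded below and their sum is bounded above, and we may assume that $s^l\to s$.

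By Lemma \ref{PF}(3), Lemma \ref{limit} and Proposition \ref{wallach}, we have $\psi_s=1$ or $\psi_s=\det^{-1}$. Let $L=Sp(1,3)$ act on the first positive and the first three negative coordinates. By Lemma \ref{PF}(3) we can choose nonnegative unit vectors $f_l\in L^2(M_l)$ with
\[
\langle\pi_l(h)f_l,f_l\rangle\longrightarrow\psi_s(A(h))\qquad\text{locally uniformly on }L .
\]

Suppose that $\psi_s=1$. As $L$ has property (T) (see \cite{BHV}), $\pi_l$ has a nonzero $L$-invariant vector for large $l$. By the Howe--Moore theorem this vector is invariant under $Sp(p,q_l)$, so it is a constant function. This is impossible in infinite volume.

Suppose now that $\psi_s=\det^{-1}$, so that $\psi_s(A(h))=|h_{11}|^{-2}$ on $L$. For $x$ in the unit ball of $\HH^3$ choose $h_x\in L$ with first column $(1-|x|^2)^{-1/2}(1,x)$. The nonnegative functions $U_l(x)=(1-|x|^2)^{-1}\pi_l(h_x)f_l$ satisfy
\[
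\langle U_l(x),U_l(x')\rangle\longrightarrow|1-x^*x'|^{-2}.
\]
An ultraproduct of real $L^2$-spaces is, as a Banach lattice, again a space $L^2(\Omega)$ (\cite[Theorem 1.b.2]{LT}). We thus obtain nonnegative functions $U(x)\in L^2(\Omega)$ with $\langle U(x),U(x')\rangle=|1-x^*x'|^{-2}$. The map $U$ is smooth because this kernel is smooth.

Let $e\in\HH^3$ be a unit vector. The function $z\mapsto|1-\bar z\,e^*x'|^{-2}$ is harmonic on the unit ball of $\HH=\R^4$, since it is constant or a multiple of a fundamental solution with pole outside the ball. Therefore $z\mapsto\langle U(ez),w\rangle$ is harmonic for every $w\in L^2(\Omega)$, and it is nonnegative if $w\geq0$. A nonnegative harmonic function $u$ on the unit ball of $\R^4$ satisfies $|\nabla u(0)|\leq4u(0)$. Hence $|\partial_eU(0)|\leq4U(0)$ almost everywhere on $\Omega$.

Let $e_1,\ldots,e_{12}$ be an orthonormal basis of $\HH^3$ over $\R$. Applying the last inequality to a countable dense set of unit vectors $e$, we get
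\[
\sum_{i=1}^{12}\bigl(\partial_{e_i}U(0)\bigr)^2\leq16\,U(0)^2\qquad\text{almost everywhere}.
\]
On the other hand, $|1-x^*x'|^{-2}=1+2\operatorname{Re}(x^*x')+\ldots$ shows that $\|U(0)\|^2=1$ and $\|\partial_{e_i}U(0)\|^2=2$. Integration over $\Omega$ gives $24\leq16$, a contradiction.
\end{proof}

\section{Horizontal families of rays}

In this section $\F$ is arbitrary and $q\geq2^{dp+1}p$. We assume that the injectivity radius of $M$ is larger than $10\varepsilon$, where $0<\varepsilon\leq1$. A constant is called uniform if it depends only on $X$ and $\varepsilon$.

\subsection{Horizontal cones}

Let $S$ be the compact manifold of totally isotropic $p$-dimensional subspaces of $V$. For $x\in X$, each $\xi\in S$ is the graph of a unique linear isometry $y\colon x\to x^\perp$, where $x^\perp$ carries the negative of the form. In this way $x$ determines a metric $|y-y'|$ on $S$. The stabilizer of $x$ acts transitively on $S$, with invariant probability measure $\nu_x$. For base points at bounded distance from each other, these metrics and measures are uniformly comparable.

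Let $\gamma(x,\xi,t)\in X$ be the graph of $\tanh(t)\,y$. For $t\geq0$ this is a geodesic ray from $x$ of speed $\sqrt p$, and its point at infinity depends only on $\xi$. By convexity of the distance function,
\begin{equation}\label{asymptotic}
\operatorname{dist}\bigl(\gamma(x,\xi,t),\gamma(x',\xi,t)\bigr)\leq\operatorname{dist}(x,x').
\end{equation}
The operator $\mathcal A_R=\mathcal A_{a_{R\one}}$ is given by $\mathcal A_Rf(x)=\int_Sf(\gamma(x,\xi,R))\,d\nu_x(\xi)$.

A tangent vector of $S$ at $\xi$ is a linear map $\xi\to V/\xi$. It is called horizontal if its image lies in $\xi^\perp/\xi$. This notion does not involve a base point, and for any base point it is expressed by $y^*\dot y=0$. We call a Lipschitz map into $S$ horizontal if its composition with every Lipschitz curve has horizontal derivative almost everywhere. If $y^*\dot y=0$, then \eqref{metric} gives, for fixed $x$ and $t$,
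\begin{equation}\label{speed}
|\dot\gamma(x,\xi,t)|=\sinh(t)\,|\dot y|,
\end{equation}
where the dot denotes the derivative along the curve in $S$. For $\F\neq\R$, a general curve would instead be stretched at the rate $e^{2t}$.

Gromov developed a general theory of horizontal maps in \cite{Gr}. For large $q$ a simple device is enough. It is the one used by Narasimhan and Ramanan (\cite{NR}) to construct universal connections, namely the addition of isometries with orthogonal images.

Let $\sigma$ be a regular Euclidean simplex of dimension at most $dp-1$, with edges of length one. Suppose that a pair $(x_\tau,\xi_\tau)\in X\times S$ is given for each nonempty face $\tau$ of $\sigma$, including $\sigma$ itself. Let $y_\tau\colon x_\tau\to x_\tau^\perp$ be the isometry with graph $\xi_\tau$. Let $W_\tau\subset V$ be the span of $x_\tau$ and of all $x_{\tau'}$ and $\xi_{\tau'}$, where $\tau'$ is a proper face of $\tau$. We call the pairs admissible if the image of $y_\tau$ lies in $W_\tau^\perp$ for every $\tau$. The space $W_\tau^\perp\subset x_\tau^\perp$ is negative definite, and
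\[
\dim W_\tau^\perp\geq q-2p(2^{dp}-2)\geq p .
\]
So admissible pairs can be chosen by induction on $\dim\tau$, with arbitrary points $x_\tau$.

\begin{lemma}\label{cone}
Admissible pairs determine a horizontal map $u\colon\sigma\to S$ with the following properties.
\begin{itemize}
\item[\rm(1)] The construction is $\bar G$-equivariant, and $u|_\tau$ depends only on the pairs attached to the faces of $\tau$.
\item[\rm(2)] If all $x_\tau$ lie in a ball $B(b,5)$, then $u$ has a uniform Lipschitz constant for the metric on $S$ determined by $b$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct $u$ by induction on the faces, in such a way that $u(z)\subset W_\tau+\xi_\tau$ for $z\in\tau$. At a vertex $\tau$ we put $u(\tau)=\xi_\tau$.

Suppose that $u$ is defined on $\partial\tau$. For $z\in\partial\tau$ let $y(z)\colon x_\tau\to x_\tau^\perp$ be the isometry with graph $u(z)$. Its image lies in $u(z)+x_\tau\subset W_\tau$, so $y_\tau^*y(z)=0$. Let $z_\tau$ be the barycenter of $\tau$. For $0\leq\theta\leq1$ we define $u((1-\theta)z_\tau+\theta z)$ as the graph of
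\[
Y=\sin(\pi\theta/2)\,y(z)+\cos(\pi\theta/2)\,y_\tau .
\]
By orthogonality, $Y$ is an isometry. Along a Lipschitz curve we have $Y^*\dot Y=\sin^2(\pi\theta/2)\,y^*\dot y=0$ almost everywhere. The graph of $Y$ lies in $W_\tau+\xi_\tau$, and (1) is clear.

For the metric determined by $x_\tau$, the Lipschitz constant on $\tau$ is bounded in terms of the Lipschitz constants on the facets of $\tau$. This is because the factor $\sin(\pi\theta/2)$ compensates for the radial projection from $z_\tau$. Each change of base point within $B(b,5)$ costs a uniform factor, and (2) follows.
\end{proof}

\subsection{Random cones}

Take a maximal $\varepsilon$-separated subset of $M$, and let $\tilde N$ be the nerve of the cover of $X$ by the open balls of radius $2\varepsilon$ around its lifts. The group $\Gamma$ acts freely on $\tilde N$, and $N=\Gamma\bs\tilde N$ is a simplicial complex. By volume comparison there is a uniform $m$ such that every simplex has at most $m$ faces and is a face of at most $m$ simplices.

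Geodesic coning gives an equivariant map $\iota\colon\tilde N\to X$ which sends each simplex into the convex hull of the corresponding centers. The image of a simplex has diameter at most $4$. A partition of unity gives an equivariant map $\kappa\colon X\to\tilde N$, and $\iota\kappa$ moves points by at most $2\varepsilon$. The induced maps $\iota\colon N\to M$ and $\kappa\colon M\to N$ are proper, and $\iota\kappa$ is properly homotopic to the identity along geodesics. Let $N'$ be the $(dp-1)$-skeleton of $N$, and let $b_\tau\in X$ be the image under $\iota$ of the barycenter of a simplex $\tau$ of $\tilde N$.

Let $\sigma$ be a simplex of $\tilde N$ of dimension at most $dp-1$. We choose admissible pairs on its faces at random, in order of increasing dimension, by the following rule:
\begin{itemize}
\item[$(*)$] The point $x_\tau$ is uniformly distributed in $B(b_\tau,1)$. Given $x_\tau$ and the pairs on the proper faces of $\tau$, the map $y_\tau$ is uniformly distributed among the isometries $x_\tau\to W_\tau^\perp$.
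\end{itemize}
Let $u$ be the resulting horizontal map, and let $F(z,t)$ be the image in $M$ of $\gamma(\iota(z),u(z),t)$. The rule is $\Gamma$-equivariant, so the law of $F$ does not depend on the lift $\sigma$ of a simplex of $N'$.

\begin{lemma}\label{hit}
Let $\lambda$ be the parameter of $M$ and let $Q\subset M$ be compact. There is a constant $C_Q$ such that, for all $\sigma$ and all $R\geq0$, the probability that $F(\sigma\times[R,R+1])$ meets $Q$ is at most
\[
C_Q\,e^{(dp-1)R}\,\varphi_\lambda(a_{R\one}).
\]
\end{lemma}

\begin{proof}
Put $b=b_\sigma$, and let $\mathbb P$ be the law of the random pairs. Let $\mathbb P'$ be the law obtained by choosing every $x_\tau$ uniformly in $B(b,5)$ and keeping the rule for $y_\tau$. As $B(b_\tau,1)\subset B(b,5)$, we have $\mathbb P\leq C\,\mathbb P'$ with a uniform $C$. It therefore suffices to estimate the probability under $\mathbb P'$. This law is invariant under the stabilizer of $b$. By Lemma \ref{cone}(1), the point $u(z)$ then has law $\nu_b$ for every fixed $z\in\sigma$.

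Choose an $e^{-R}$-dense subset $\{z_i\}$ of $\sigma$ with at most $Ce^{(dp-1)R}$ elements. Let $z\in\sigma$ and $t\in[R,R+1]$, and take $z_i$ within $e^{-R}$ of $z$. By \eqref{asymptotic}, \eqref{speed} and Lemma \ref{cone}(2), the point $\gamma(\iota(z),u(z),t)$ lies within a uniform distance $D$ of $\gamma(b,u(z_i),R)$. Let $Q'$ be the closed $D$-neighborhood of $Q$. Summing over $i$, we see that the probability in question is at most
\[
Ce^{(dp-1)R}\,(\mathcal A_R1_{Q'})(b).
\]

Let $Q''$ be the closed $1$-neighborhood of $Q'$. For $x\in B(b,\varepsilon)$, inequality \eqref{asymptotic} and $\nu_b\leq C\nu_x$ give $(\mathcal A_R1_{Q'})(b)\leq C(\mathcal A_R1_{Q''})(x)$. The ball $B(b,\varepsilon)$ embeds in $M$. Squaring, integrating over this ball and using Lemma \ref{PF}(2), we obtain
\[
(\mathcal A_R1_{Q'})(b)\leq C\,\|\mathcal A_R1_{Q''}\|_{L^2(M)}\leq C\vol(Q'')^{1/2}\,\varphi_\lambda(a_{R\one}),
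\]
with constants that depend neither on $\sigma$ nor on $R$.
\end{proof}

It is essential that this estimate is the same for all simplices. This allows us to make good choices for all of them at once, by a sequential argument in the spirit of the Lov\'asz local lemma.

\begin{theorem}\label{push}
If the parameter of $M$ satisfies $\beta(\lambda)>dp-1$, then $\iota\colon N'\to M$ extends to a proper map $F\colon N'\times[0,\infty)\to M$.
\end{theorem}

\begin{proof}
Let $Q_1\subset Q_2\subset\ldots$ be compact sets whose interiors exhaust $M$, and put $\delta=\frac12(2m)^{-m}$. By \eqref{decay}, the bound in Lemma \ref{hit} is summable over the integers $R\geq0$. So there are integers $R_i$ such that, for every simplex $\sigma$ of $N'$, the set $F(\sigma\times[R_i,\infty))$ meets $Q_i$ with probability at most $2^{-i}\delta$. Let $B_\sigma$ be the event that this happens for some $i\geq1$. It depends only on the pairs attached to the faces of $\sigma$, and it has probability at most $\delta$.

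Enumerate the simplices of $N'$ so that each one comes after its proper faces. We fix the pairs in this order, for one lift of each simplex, and extend them $\Gamma$-equivariantly. Distinct faces of a simplex of $\tilde N$ lie in distinct orbits, so this imposes no relation among the pairs on one simplex. At every stage let $p_\sigma$ be the probability of $B_\sigma$ when the pairs not yet fixed are chosen according to $(*)$.

Let $\tau$ be the next simplex, and choose its pair according to $(*)$. This changes $p_\sigma$ only for the at most $m$ simplices $\sigma$ containing $\tau$. For each of them the new value of $p_\sigma$ has the old value as its mean. By Markov's inequality, it exceeds $2m$ times the old value with probability at most $1/(2m)$. Hence we can fix the pair on $\tau$ so that no $p_\sigma$ grows by a factor larger than $2m$.

Each $p_\sigma$ changes at most $m$ times. Its final value is $0$ or $1$ and is at most $(2m)^m\delta<1$. Thus none of the events $B_\sigma$ occurs.

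By Lemma \ref{cone}(1), the maps on the individual simplices fit together to a continuous map $F\colon N'\times[0,\infty)\to M$ with $F(\cdot,0)=\iota$. If $F(z,t)\in Q_i$, then $t\leq R_i$, and so $\iota(z)$ lies within distance $\sqrt p\,R_i$ of $Q_i$. Since $\iota$ is proper, $F^{-1}(Q_i)$ is compact.
\end{proof}

\section{The bound for the cohomological dimension}

We can now prove Theorem \ref{grass}. Put $q_0=2^{dp+1}p$ if $\F=\R$ or $\F=\C$. If $\F=\HH$, let $q_0$ be the larger of this number and the number $q_1(p)$ from Proposition \ref{gapH}. Let $q\geq q_0$ and $n=dpq$.

Let $\Gamma$ be as in (1). By a theorem of Serre (\cite[Chapter VIII, Theorem 3.1]{Br}), the cohomological dimension of a torsion-free group does not change on passing to a subgroup of finite index. So we may assume that $\Gamma\subset\bar G$. Propositions \ref{gapRC} and \ref{gapH} give $\beta(\lambda)>dp-1$, and Theorem \ref{push} provides a proper map $F$.

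Let $\mathcal V$ be a local coefficient system on $M$ and let $j\leq dp-1$. We claim that the locally finite homology group $H^{\rm lf}_j(M;\mathcal V)$ vanishes. Since $\iota\kappa$ is properly homotopic to the identity, every class has the form $\iota_*[c]$, where $c$ is a locally finite simplicial $j$-cycle in $N$ with coefficients in $\iota^*\mathcal V$. This cycle lies in $N'$. The coefficient system $F^*\mathcal V$ is constant along the factor $[0,\infty)$, so $c\times[0,\infty)$ is a locally finite chain with coefficients in $F^*\mathcal V$. Up to sign, its boundary is $c\times\{0\}$. As $F$ is proper, its image is a locally finite chain in $M$ which bounds $\iota_*c$. This proves the claim.

The manifold $M$ is aspherical. Poincar\'e duality, with coefficients twisted by the orientation character, now shows that $H^{n-j}(\Gamma;\mathcal V)=0$ for every $\Z\Gamma$-module $\mathcal V$ and every $j\leq dp-1$. Therefore $\cd(\Gamma)\leq n-dp=dp(q-1)$.

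For (2), let $\mathcal O\subset\F$ be the ring generated by $\sqrt2$ and the standard imaginary units of $\F$. Consider the form
\[
|v_1|^2+\ldots+|v_p|^2-\sqrt2\,\bigl(|v_{p+1}|^2+\ldots+|v_{p+q}|^2\bigr).
\]
Its Galois conjugate is definite. Hence its unitary group over $\mathcal O$ is a cocompact lattice in $U(p,q;\F)$ (see \cite{WM}). For the same reason, the stabilizer of the last basis vector in this lattice is a cocompact lattice in $U(p,q-1;\F)$. Pass to a torsion-free subgroup of finite index by Selberg's lemma. The stabilizer then acts freely and cocompactly on $X_{p,q-1}(\F)$. So it has cohomological dimension $dp(q-1)$, and in particular infinite index. This completes the proof of Theorem \ref{grass}, and with it the proof of Theorem \ref{main}.

\begin{remark}
Theorem \ref{grass} implies a statement of Lefschetz type. Let $M_0$ be a closed manifold covered by $X_{p,q}(\F)$, where $q\geq q_0$, and let $f\colon Y\to M_0$ be a map from a connected complex. If $f$ is nonzero on homology, with any coefficients, in some degree larger than $dp(q-1)$, then $f_*\pi_1(Y)$ has finite index in $\pi_1(M_0)$. Otherwise $f$ would factor through a covering of infinite volume, whose homology vanishes in that degree.
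\end{remark}

\begin{remark}
For $\F=\C$ and $\F=\HH$ the assumption on the injectivity radius cannot be dropped. A maximal unipotent subgroup of $G$ has dimension $n-p$ and contains cocompact lattices. These groups have infinite covolume in $G$ and cohomological dimension $n-p>n-dp$.
\end{remark}

Two questions are left open by our method.
\begin{itemize}
\item[1.] Does the conclusion of Theorem \ref{main} hold for every irreducible Riemannian symmetric space of noncompact type and rank at least two?
\item[2.] If equality holds in Theorem \ref{grass}(1), does $\Gamma$ preserve a totally geodesic submanifold of codimension $dp$ and act cocompactly on it?
\end{itemize}

\end{document}
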